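# Optimal Rounding for $k$-Median with Knapsack and Coverage Constraints

Claude

*Autonomous unpublished manuscript*

## Abstract

In the generalized $k$-median problem, the open facilities and the served clients must satisfy $r$ knapsack and coverage constraints. It contains $k$-median with outliers, knapsack median and colorful $k$-median. We round its natural LP relaxation at cost $1+2/e+\varepsilon$ times the LP value, with $\mathrm{poly}(r/\varepsilon)$ facilities exempt from the budgets. The previous ratio for such a pseudo-approximation was $6.387$. Ours matches the hardness threshold of plain $k$-median. For fixed $r$, we obtain the same ratio with exact coverage and with every budget exceeded by a factor of at most $1+\varepsilon$.

The main idea is to measure the violation of the constraints in a norm defined by the LP itself. In this norm, the total movement of the rounding process is bounded independently of the number of facilities and of their weights. The final violation can then be cancelled by mixing in a small multiple of a second fractional solution.

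## 1 Introduction

The $k$-median problem asks for $k$ facilities that minimize the total distance from the clients to their nearest facility. Its approximability is now understood. A ratio below $1+2/e$ is NP-hard [Fei98, JMS02], and $1+2/e+\varepsilon$ was recently achieved in [OAI26].

Applications rarely come with a cardinality constraint alone. Some clients are noise and should be discarded, facilities consume several resources, and each group of clients may be promised a minimum level of service. The following problem of Gupta, Moseley and Zhou [GMZ21] captures these requirements.

**Definition 1.1 (Generalized $k$-median).** The input is a set $F$ of facilities, a set $C$ of clients, a metric $d$ on $F\cup C$, and $r\ge1$ constraints with nonnegative integer data. A solution opens $S\subseteq F$ and serves $C^*\subseteq C$, at cost $\sum_{j\in C^*}d(j,S)$. Each constraint is either a *knapsack constraint* $\sum_{i\in S}w_i\le W$ or a *coverage constraint* $\sum_{j\in C^*}p_j\ge M$.

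The constraint $|S|\le k$ with one coverage constraint gives $k$-median with outliers. With one coverage constraint for each group of clients, it gives colorful $k$-median.

The natural LP has an unbounded integrality gap already with outliers. Krishnaswamy, Li and Sandeep [KLS18] showed that the gap is caused by the last few fractional facilities: if these may be opened, iterative rounding loses a factor of $7.081$. Gupta, Moseley and Zhou extended this to $r$ constraints, with ratio $6.387$ and $O(r)$ fractional facilities. These results leave open whether side constraints make the rest of the rounding any harder.

### 1.1 Our Results

We show that they do not. Throughout, $\beta=1+2/e$.

**Theorem 1.2.** Given $\varepsilon\in(0,1/4)$ and a feasible solution of the natural LP of cost $L$, a randomized algorithm running in expected time polynomial in the input size and $1/\varepsilon$ finds $X\subseteq S\subseteq F$ and $c\in[0,1]^C$ such that:

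- (a) $|X|=O(r^3\varepsilon^{-4}\log^2(1/\varepsilon))$, and $S\setminus X$ satisfies every knapsack constraint;
- (b) $c$ satisfies every coverage constraint and has at most $r$ fractional entries;
- (c) $\mathbb E\sum_j c_j\,d(j,S)\le(\beta+\varepsilon)L$.

The number of constraints need not be constant here. When it is, we obtain integral solutions of three kinds.

**Theorem 1.3.** For fixed $r$ and $\varepsilon$, each of the following can be found in expected polynomial time, at expected cost at most $(\beta+\varepsilon)\mathrm{OPT}$.

- (a) A solution that meets all coverage constraints, and meets all knapsack constraints once $O_{r,\varepsilon}(1)$ facilities are exempted.
- (b) A solution that meets all coverage constraints and exceeds each budget by a factor of at most $1+\varepsilon$.
- (c) If $|S|\le k$ is the only knapsack constraint, a solution with at most $k$ facilities that meets a $1-\varepsilon$ fraction of each coverage requirement.

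If $C\subseteq F$, then (a) holds for arbitrary $r$, with $\mathrm{poly}(r/\varepsilon)$ exempt facilities.

The ratio $\beta$ is optimal unless $\mathrm{NP}\subseteq\mathrm{BPP}$, because a constant number of extra facilities does not make $k$-median easier to approximate [LS16]. Some relaxation of the constraints is also necessary in general. With two knapsack constraints, deciding whether the optimum is zero encodes Partition: give each item of size $a$ a client and two collocated facilities with weights $(a,0)$ and $(0,a)$.

These results are pseudo-approximations, and they use more exempt facilities than [GMZ21]. We do not remove the relaxation in the special cases where it may be avoidable, such as colorful $k$-median. We also do not settle general matroid median, or the integrality gap of the $k$-median LP with exactly $k$ facilities.

### 1.2 Our Techniques

#### 1.2.1 Satisfying the Constraints in Expectation

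We start from the randomized rounding of Byrka et al. [B+26a]. It opens a random facility and removes nearby fractional mass so that all marginals are preserved. We use the removal rule and potential function of [OAI26], in the one-opening formulation of Hajiaghayi, Mahdian and Mirrokni [HMM26].

With outliers, a client may be only partly served. We give each client an explicit update rule under which its coverage is a martingale and the potential argument remains valid. All $r$ constraints are then preserved in expectation.

#### 1.2.2 Satisfying Them in One Solution

A single opening can move the constraints a long way, the weights can have many scales, and some constraints can be nearly dependent. For the cardinality constraint, [B+26a, OAI26, B+26b] first put the LP solution on a constant grid and then steer the number of open facilities. We need neither step.

Instead, consider the changes to the $r$ constraint values that an LP solution of cost $O(L)$ can make in both directions. They form a symmetric convex body, which defines a norm. Our key lemma says that the process moves at expected speed $O(r)$ in this norm. The reason is that any subset of the available openings can be executed simultaneously at half strength, and the result is still a cheap LP solution.

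It follows that few long steps occur. We shorten them, at the price of one exempt facility each; splitting large operations also appears in [B+26b]. A martingale with short steps and bounded total length ends close to its start. By the definition of the norm, its error is cancelled by an $\varepsilon$ multiple of another cheap LP solution. We round this mixture with the method of [KLS18], in a way that charges its constant factor only to the $\varepsilon$ part.

### 1.3 Related Work

Clustering with outliers was introduced by Charikar et al. [CKMN01], and Chen [Che08] gave the first constant approximation for $k$-median with outliers. For true approximations, [GMZ21] improved the ratios of [KLS18] to $6.994+\varepsilon$ with outliers and $6.387+\varepsilon$ for knapsack median. The ratio $\beta+\varepsilon$ is known for outliers and colorful $k$-median in time exponential in $k$ and the number of outliers [AISX23].

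Several coverage constraints have been studied for $k$-center [BIPV19, AAKZ20], and for facility location and $k$-median under the name of fair outliers [DKR26]. For plain $k$-median, the result of [OAI26] followed the $(2+\varepsilon)$-approximations of [CGLSS25, B+26a].

### 1.4 Paper Outline

Section 2 fixes notation and states an inequality used in the cost analysis. Section 3 recalls a coarse rounding. Section 4 describes and analyzes the main process, and Section 5 cancels its error, proving Theorem 1.2. Section 6 proves Theorem 1.3, and Section 7 proves the inequality.

## 2 Preliminaries

The natural LP minimizes $\sum_{i,j}d(i,j)x_{ij}$ subject to
$$0\le x_{ij}\le y_i\le1,\qquad c_j:=\sum_ix_{ij}\le1,$$
together with $\sum_iw_iy_i\le W$ for each knapsack constraint and $\sum_jp_jc_j\ge M$ for each coverage constraint. The *usage* $U(y,c)\in\mathbb R^r$ lists the left-hand sides of these $r$ constraints. The given solution is $(x^0,y^0)$, with cost $L$ and usage $U_0$. We write $z^+=\max\{z,0\}$.

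For $\nu,m\in[0,1]$, define
$$A(\nu)=3-2\int_0^1e^{-\nu s}\,ds,\qquad P=P(\nu)=\tfrac12A'(\nu),\qquad \alpha(\nu,m)=A(\nu)+2P\,(m-\nu),$$
and let $\bar\alpha=\alpha(\nu,1)$. The function $A$ is increasing and concave, with $A(0)=A'(0)=1$ and $A(1)=\beta$. Hence $1\le\alpha\le2$ and $\alpha(1,m)\le\beta$. The equation $\nu A'+(1+\nu)A=1+3\nu$ and its derivative give
$$1+3m-(1+m)\alpha-2Pm=\nu A''(\nu)(m-\nu)-2P(m-\nu)^2. \tag{1}$$

The next lemma is a version of the comparison inequality of [OAI26], written in the notation of [HMM26]. We claim no novelty for it, and we prove the form we need in Section 7.

**Lemma 2.1.** Fix $\nu,m\in[0,1]$ and a probability distribution on a finite index set. Let $D_i\ge0$ have mean $1$, and let $R_i\ge0$ and $s_i,q_{ti}\in[0,1]$. Suppose that $(1-Pq_{ti})R_i\le D_i+D_t$ whenever $q_{ti}<1$. Put $\rho_i=\mathbb E_tq_{ti}$ and
$$\begin{aligned}Z_i={}&(1-Ps_i)\big[(1-\rho_i)R_i-D_i-1\big]+\rho_i\big[(\alpha-1)D_i+2Pm-Pms_i(D_i+1)\big]\\&-\mathbb E_t\,(1-q_{ti})(D_t-\bar\alpha D_i)^+ .\end{aligned}$$
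Then $\mathbb E_iZ_i\le2P(m-\nu)^2$.

We describe the algorithm in real arithmetic. To run it with $b$-bit numbers, for a sufficiently large polynomial $b$, round the state down after each step, approximate $P$, and enlarge the set $K$ of Section 4.3 by a cube of side $2^{-b/2}$. The usage is then preserved up to an exponentially small error. This does not affect Theorem 1.3, whose solutions and constraints are integral.

## 3 A Coarse Rounding

The following is the iterative rounding of [KLS18], with its two side constraints replaced by arbitrary equalities as in [GMZ21].

**Lemma 3.1.** Let $0\le x_{ij}\le y_i\le1$ and $c_j=\sum_ix_{ij}\le1$. Suppose we are given client weights $\omega_j\ge0$ and $r'$ linear functions of $(y,c)$. In polynomial time we can split the facilities into collocated copies, which inherit their coefficients, and find $y',c'$ with entries in $[0,1]$ such that:

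- the $r'$ functions keep their values;
- at most $2r'$ copies are fractional;
- $\sum_j\omega_jc'_j\,d(j,\operatorname{supp}y')\le10\sum_{i,j}\omega_jd(i,j)x_{ij}$.

*Proof.* Split facilities so that $x_{ij}\in\{0,y_i\}$, and let $F_j=\{i:x_{ij}>0\}$. Let $d'$ round each positive distance up to a power of two.

Every client starts as *partial*. A partial client has coverage $y(F_j)$, the constraint $y(F_j)\le1$, and cost $\sum_{i\in F_j}d'(i,j)y_i$.

A *full* client has coverage $1$, radius $\varrho_j=\max_{i\in F_j}d'(i,j)$, and inner set $B_j=\{i\in F_j:d'(i,j)<\varrho_j\}$. Its constraint is $y(B_j)\le1$, and its cost is $\sum_{i\in B_j}d'(i,j)y_i+(1-y(B_j))\varrho_j$.

We also keep a set $Q$ of full clients with disjoint sets $F_j$, initially empty, and require $y(F_j)=1$ for $j\in Q$. Repeatedly find a vertex of minimum weighted cost subject to these constraints, $0\le y\le1$, and the $r'$ equalities. If a partial client's constraint is tight, make it full. Otherwise, if a full client's constraint is tight, replace $F_j$ by $B_j$. After either change, check whether a member of $Q$ of radius at most $\varrho_j$ meets $F_j$. If none does, insert $j$ into $Q$ and delete the members that meet it. These changes preserve feasibility and cost, and only polynomially many can occur.

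At the end no client inequality is tight. An equality $y(F_j)=1$ containing a fractional variable contains at least two. So the number $n'$ of fractional variables satisfies $n'\le n'/2+r'$.

If $j$ is ever in $Q$ with radius $\varrho$, then the final support has a point within $3\varrho$ of $j$. This is clear if $j$ stays in $Q$. Otherwise it is deleted by a client of radius at most $\varrho/2$, which is within $3\varrho/2$ of $j$, and we apply induction on the radius.

After its last change, each full client $j$ meets a member of $Q$ of radius at most $\varrho_j$, possibly itself. It is therefore within $5\varrho_j$ of the support. The true cost is at most five times the auxiliary cost, which is at most twice the initial cost. ∎

## 4 The Rounding Framework

### 4.1 The State and the Operations

The process runs over time $t\in[0,T]$, and we put $\nu=e^{-t}$. Its state consists of:

- a set $S$ of open facilities;
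- the *live mass* $y_i$ and the *paid mass* $o_i$ of each facility;
- for each client $j$, a *live assignment* $x_{ij}\le y_i$ and a *backup share* $g_j\ge0$.

Initially $(x,y)=(x^0,y^0)$, and $S$, $o$ and $g$ are empty or zero. When discussing one client we drop its index and write
$$d_i=d(i,j),\qquad m=\sum_ix_i,\qquad V=\sum_ix_id_i,\qquad b=d(j,S),\qquad c=m+g\le1.$$
Its potential is
$$\varphi=\alpha(\nu,m)V+gb.$$
While $S$ is empty we have $g=0$, and we take $gb=0$. The usage of the state is $U(y+o,c)$.

A *source* is a facility with positive live mass, or a dummy $\star$ with $y_\star=1$ and $x_\star=0$. The dummy opens nothing. For each facility $i$ we choose a radius $R_i$ and removal coefficients $q_{hi}\in[0,1]$ with $\sum_hy_hq_{hi}=1$, summed over all sources:

- If the live mass collocated with $i$ exceeds $1$, take $R_i=0$. Give the collocated sources equal coefficients and all other sources coefficient $0$.
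- If the total live mass $Y$ is less than $1$, take $R_i$ to be twice the diameter. Put $q_{hi}=1$ for $h\in F$, and $q_{\star i}=1-Y$.
- Otherwise put $q_{\star i}=0$ and $q_{hi}=\min\{1,(1-d(h,i)/R_i)^+/P\}$. By continuity, some $R_i>0$ makes the sum equal to $1$.

In all cases, for sources $h\in F$,
$$q_{hi}>0\Rightarrow d(h,i)\le(1-Pq_{hi})R_i,\qquad q_{hi}<1\Rightarrow d(h,i)\ge(1-Pq_{hi})R_i. \tag{2}$$

For a client and a facility $i$, define
$$n_i=\sum_hx_h(1-q_{hi}),\qquad N_i=\sum_h(y_h-x_h)q_{hi}=n_i+1-m.$$
Note that $n_i=0$ if $q_{\star i}>0$. If $N_i=0$, then $m=1$ and $n_i=g=0$, and we omit all terms with denominator $N_i$.

A source $h$ has two *outcomes* for the client.

- **Direct** (for $h\in F$). Put $x'_i=x_i(1-q_{hi})$ if $\bar\alpha d_i<d_h$, and $x_i'=0$ otherwise. Put $g'=1-\sum_ix'_i$.
- **Indirect.** Put $x'_i=x_i(1-q_{hi})$ and $g'=g+\sum_ix_iq_{hi}(n_i+g)/N_i$.

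Since $n_i+g\le N_i$, the indirect outcome does not increase $c$.

The *operation* $(h,\xi)$, for $\xi\in(0,1]$, does the following. Unless $h=\star$, it adds $h$ to $S$ and $\xi$ to $o_h$. It multiplies each $y_i$ by $1-\xi q_{hi}$. Each client moves to the convex combination of its old state, its direct outcome and its indirect outcome, with weights
$$1-\xi,\qquad \xi\,x_h/y_h,\qquad \xi\,(1-x_h/y_h).$$
This preserves $x\le y$ and $c\le1$. The usage changes by $\xi\Delta_h$, where $\Delta_h$ does not depend on $\xi$.

### 4.2 The Effect of One Operation

For a quantity $f$ of one client, define its *drift*
$$\mathcal Df=\sum_h\big[x_h(f^{\mathrm{dir},h}-f)+(y_h-x_h)(f^{\mathrm{ind},h}-f)\big].$$
The outcomes are evaluated with $h$ open and $\nu$ unchanged.

**Lemma 4.1.** We have $\sum_hy_h\Delta_h=0$. For every client, $-2x_i\le\mathcal Dx_i\le-x_i$.

*Proof.* Facility $i$ gains paid mass at rate $y_i$ and loses live mass at rate $y_i\sum_hy_hq_{hi}=y_i$. The direct outcomes contribute $m(1-c)$ to $\mathcal Dc$. The indirect ones contribute
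$$-\sum_ix_i(N_i-n_i-g)=-m(1-c).$$
Finally, $x_i$ decreases at rate at least $x_i\sum_hy_hq_{hi}$ and at most $x_i(m+N_i)$. ∎

The next calculation follows the one-client analysis of [HMM26], with $g$ in place of $1-m$.

**Lemma 4.2.** $\mathcal D\varphi\le\nu A''(\nu)(m-\nu)V$.

*Proof.* In the direct outcome the new value of $b$ is at most $d_h$, so
$$\varphi^{\mathrm{dir},h}\le d_h-\sum_ix_i(1-q_{hi})(d_h-\bar\alpha d_i)^+.$$
The direct outcomes therefore contribute at most
$$V-m\alpha V-mgb-\sum_{h,i}x_hx_i(1-q_{hi})(d_h-\bar\alpha d_i)^+. \tag{3}$$

For the indirect outcome, let $\mu_h=\sum_ix_iq_{hi}$ and $V_h=\sum_ix_iq_{hi}d_i$. The new value of $b$ is at most both $b$ and $d_h$. Hence
$$\varphi^{\mathrm{ind},h}-\varphi\le-\alpha V_h-2P\mu_hV+2P\mu_hV_h+\sum_ix_iq_{hi}\frac{n_id_h+gb}{N_i}.$$
From $2q_{hi}q_{ht}\le q_{hi}^2+q_{ht}^2$ we get $2\mu_hV_h\le\sum_ix_iq_{hi}^2(md_i+V)$. By (2), $d_h\le d_i+(1-Pq_{hi})R_i$ whenever $n_iq_{hi}>0$.

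Let $s_i=\sum_h(y_h-x_h)q_{hi}^2/N_i\in[0,1]$, with $s_i=0$ if $N_i=0$. The indirect outcomes contribute at most
$$mgb+\sum_ix_i\Big[-N_i(\alpha d_i+2PV)+Ps_iN_i(md_i+V)+n_i\big(d_i+(1-Ps_i)R_i\big)\Big]. \tag{4}$$

The terms $mgb$ in (3) and (4) cancel. If $V=0$, then (2) gives $n_iR_i=0$ whenever $x_i>0$, and everything else vanishes.

Otherwise use the distribution $x_i/m$, and divide all distances and radii by $V/m$. The hypothesis of Lemma 2.1 follows from (2) and the triangle inequality. Substituting $n_i=m(1-\rho_i)$ and $N_i=1-m\rho_i$, the sum of (3) and (4) is
$$V\big[1+3m-(1+m)\alpha-2Pm+m\,\mathbb E_iZ_i\big].$$
Lemma 2.1 and (1) finish the proof. ∎

### 4.3 A Norm Defined by the LP

Set
$$T=\ln(1/\varepsilon),\qquad \delta=\frac{\varepsilon^3}{8r^2T},\qquad N=\Big\lceil\frac{8rT}{\delta\varepsilon}\Big\rceil .$$
Let $K$ be the set of usages $U(y,c)$ of all nonnegative triples $(x,y,f)$ satisfying
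$$x_{ij}\le y_i+f_i,\qquad c_j=\sum_ix_{ij}\le1,\qquad\sum_if_i\le N,\qquad\sum_{i,j}d(i,j)x_{ij}\le6L. \tag{5}$$
We call $f$ the *free mass*, since it does not count towards the usage. Define
$$K^\circ=\{z\in\mathbb R^r:U_0+z\in K\text{ and }U_0-z\in K\}.$$
This is a symmetric polytope. It is bounded because usages are nonnegative, and we can optimize over it by linear programming.

We can therefore compute a $2$-approximate barycentric spanner [AK04]. This is a basis of $\operatorname{span}K^\circ$, contained in $K^\circ$, in which every point of $K^\circ$ has coordinates in $[-2,2]$. Extend the coordinate functions linearly to $\mathbb R^r$, and let $\|z\|$ be the sum of their absolute values. By symmetry and convexity,
$$z\in\operatorname{span}K^\circ\ \text{ and }\ \|z\|\le1\quad\Longrightarrow\quad z\in K^\circ. \tag{6}$$

### 4.4 The Algorithm

Let $\tau$ be a sufficiently small absolute constant times $\varepsilon/(|F|+1)$. Start at $t=0$, and repeat the following step until $t=T$.

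1. Compute $\xi_h=\min\{1,\delta/\|\Delta_h\|\}$ for each source $h$.
2. Put $\tau'=\min\{\tau,\ T-t,\ 1/\sum_h(y_h/\xi_h)\}$.
3. Perform operation $(h,\xi_h)$ with probability $\tau'y_h/\xi_h$. With the remaining probability, perform none.
4. Increase $t$ by $\tau'$.

An operation with $\xi_h<1$ is *shortened*. After $N$ shortened operations, the run *aborts* and its state is frozen.

When the third term of the minimum defines $\tau'$, the step performs a shortened operation with probability at least $1/2$. So the expected number of steps is at most $T/\tau+1+2N$.

### 4.5 Analysis

By the *state at time $t$* we mean the state after all steps that end by time $t$. The length of a step is known before its random choice, so the number of these steps is a stopping time.

**Lemma 4.3.** The usage is a martingale. At every time, $\mathbb E\sum_j\varphi_j\le(\beta+\varepsilon)L$. The expectation of $\sum_jV_j$ at time $T$, counting aborted runs as zero, is at most $\varepsilon L$.

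*Proof.* The first claim is Lemma 4.1. The same lemma shows that a step decreases $V$ in expectation by between $\tau'V$ and $2\tau'V$, and likewise for $m$. Thus $e^tV$ is a supermartingale, which gives the last claim.

The three live assignments combined in an operation are ordered coordinatewise. By Chebyshev's sum inequality, the value of $mV$ at their convex combination is at most the same combination of the three values. The same is therefore true of $\varphi$. With $\nu$ held fixed, the expected change of $\varphi$ in a step is at most $\tau'\mathcal D\varphi$.

Next, $\partial_t\alpha=-\nu A''(\nu)(m-\nu)$. Since $m$ and $V$ only decrease, at the rates just noted, advancing $\nu$ adds
$$-\tau'\nu A''(\nu)(m-\nu)V+O(\tau'^2V)$$
in expectation. Lemma 4.2 cancels the first term. Hence $\varphi+C_0\tau V$ is a supermartingale for an absolute constant $C_0$. Initially its sum over the clients is at most $(\beta+C_0\tau)L\le(\beta+\varepsilon)L$. ∎

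The next lemma is the heart of the argument.

**Lemma 4.4.** Fix a state and numbers $\sigma_h\in[0,1]$. There is a nonnegative triple satisfying the first three conditions of (5), of cost at most $3\sum_j\varphi_j$, whose usage is
$$U(y+o,c)+\tfrac12\sum_h\sigma_hy_h\Delta_h.$$

*Proof.* Give facility $i$ the mass
$$\hat y_i=y_i\Big(1-\tfrac12\sum_h\sigma_hy_hq_{hi}\Big)+\tfrac12\sigma_iy_i+o_i.$$
Put $f_i=1$ if $i$ was opened by a shortened operation, and $f_i=0$ otherwise. Then $\sum_if_i\le N$, and $o_i+f_i\ge1$ for all $i\in S$.

Fix a client, and let $s$ be its nearest open facility. Represent its state by the assignment $a=x+g\mathbf e_s$. Represent the outcomes of source $h$, with their respective vectors $x'$, by
$$a^{\mathrm{dir},h}=x'+g'\mathbf e_h,$$
$$a^{\mathrm{ind},h}=x'+\Big(g+\sum_i\frac{x_iq_{hi}\,g}{N_i}\Big)\mathbf e_s+\Big(\sum_i\frac{x_iq_{hi}n_i}{N_i}\Big)\mathbf e_h .$$
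Assign the client according to
$$\hat a=a+\tfrac12\sum_h\sigma_h\big[x_h(a^{\mathrm{dir},h}-a)+(y_h-x_h)(a^{\mathrm{ind},h}-a)\big].$$
By linearity the usage is as claimed. The coverage is at most $c+\frac12m(1-c)\le1$.

We check the three parts of $\hat a$ against the three parts of the available mass.

- The live part at $i$ is nonnegative by Lemma 4.1. It is at most $x_i(1-\frac12\sum_h\sigma_hy_hq_{hi})$.
- The part sent to a source $h$ lies between $0$ and $\frac12\sigma_hy_h$.
- The backup part at $s$ lies between $0$ and $g+\frac12mg\le1\le o_s+f_s$.

Thus $0\le\hat a\le\hat y+f$.

For the cost, (2) gives $n_iR_i\le\sum_tx_t(d_i+d_t)=md_i+V$. Discarding all decreases, the cost of $\hat a$ is at most
$$V+gb+\tfrac12\Big[V+mgb+\sum_ix_in_i(d_i+R_i)\Big]\le3V+\tfrac32gb\le3\varphi.\qquad∎$$

**Lemma 4.5.** At every time $t<T$, we have $\mathbb E\sum_hy_h\|\Delta_h\|\le8r$, counting aborted runs as zero. Every displacement that can occur lies in $\operatorname{span}K^\circ$.

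*Proof.* Let $\sigma$ be any function of the state at time $t$, set to zero on aborted runs. Average the triples of Lemma 4.4 over the randomness of the run. By Lemma 4.3, the expected usage of the state is $U_0$ and the average cost is at most $6L$. Therefore $U_0+z\in K$, where
$$z=\tfrac12\,\mathbb E\sum_h\sigma_hy_h\Delta_h .$$
Replacing $\sigma$ by $1-\sigma$ on the runs that have not aborted changes $z$ to $-z$, by Lemma 4.1. So $z\in K^\circ$.

Given a linear function $\ell$, choose $\sigma_h=1$ if $\ell(\Delta_h)>0$, and $\sigma_h=0$ otherwise. Using Lemma 4.1 again,
$$\mathbb E\sum_hy_h|\ell(\Delta_h)|=4\ell(z)\le4\max_{K^\circ}\ell .$$
Apply this to the coordinate functions for the first claim, and to the functions vanishing on $K^\circ$ for the second. ∎

Let $E$ be the final usage minus $U_0$. Call the run *successful* if it does not abort and $\|E\|\le\varepsilon$.

**Lemma 4.6.** The run is successful with probability at least $1-2\varepsilon$.

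*Proof.* Integrating Lemma 4.5 over time gives
$$\mathbb E\sum_{\text{steps}}\tau'\sum_hy_h\|\Delta_h\|\le8rT.$$
A shortened operation has probability $\tau'y_h\|\Delta_h\|/\delta$. The expected number of them is therefore at most $8rT/\delta\le\varepsilon N$, and the run aborts with probability at most $\varepsilon$.

Martingale increments are orthogonal, and $\xi_h\|\Delta_h\|\le\delta$. By Cauchy–Schwarz over the at most $r$ coordinates,
$$\mathbb E\|E\|^2\le r\,\mathbb E\sum_{\text{steps}}\tau'\sum_h\frac{y_h}{\xi_h}\,\xi_h^2\|\Delta_h\|^2\le8r^2T\delta=\varepsilon^3 .$$
Hence $\|E\|>\varepsilon$ has probability at most $\varepsilon$. ∎

## 5 Restoring the Constraints

Fix a successful run. We apply Lemma 3.1 twice, first to the remaining live mass and then to a mixture that cancels $E$. Each time, the factor $10$ multiplies only a small cost.

**Lemma 5.1.** We can find $y^1\ge0$, $c^1\in[0,1]^C$ and $S^1\subseteq F$ such that $U(y^1,c^1)=U_0+E$, at most $N+2r+2$ facilities of $S^1$ have $y^1_i<1$, and
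$$L^1:=\sum_jc^1_j\,d(j,S^1)\le\sum_j(\varphi_j+10V_j).$$

*Proof.* Put $\pi_j=g_j/(1-m_j)\in[0,1]$, with $\pi_j=0$ if $m_j=1$. Then $c_j=\pi_j+(1-\pi_j)m_j$.

Apply Lemma 3.1 to the live solution $(x,y)$, whose coverage vector is $m$. Preserve the following $r+1$ functions:

- each knapsack function of $y$;
- $\sum_jp_j(1-\pi_j)m_j$ for each coverage constraint;
- $\sum_j\pi_jb_jm_j$.

Let $(y',m')$ be the result, with the values of copies added up at each facility. Define
$$y^1=o+y',\qquad c_j^1=m_j'+\pi_j(1-m_j'),\qquad S^1=S\cup\operatorname{supp}y'.$$
The usage is unchanged. A facility of $S^1$ with $y_i^1<1$ was opened by a shortened operation or has a fractional copy.

The part $m'_j$ of the coverage costs at most $10\sum_jV_j$ in total. The other part costs at most
$$\sum_j\pi_j(1-m'_j)b_j=\sum_j\pi_j(1-m_j)b_j=\sum_jg_jb_j.\qquad∎$$

*Proof of Theorem 1.2.* By Lemma 4.5 and (6), we have $(1-\varepsilon)E/\varepsilon\in K^\circ$. Solving an LP gives a triple $(x^*,y^*,f^*)$ satisfying (5), with coverage $c^*$ and usage $U_0-(1-\varepsilon)E/\varepsilon$. Consequently
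$$(1-\varepsilon)U(y^1,c^1)+\varepsilon U(y^*,c^*)=U_0. \tag{7}$$

We build an auxiliary instance. At each facility $i$ place two copies:

- an *ordinary* copy of mass $(1-\varepsilon)y^1_i+\varepsilon y^*_i$;
- a *free* copy with zero weights and mass $(1-\varepsilon)\mathbf 1[i\in S^1,\ y_i^1<1]+\varepsilon f^*_i$.

Truncate each mass at $1$, which only lowers the knapsack usage. The total free mass is at most $N+2r+2$.

Let $s(j)$ be the facility of $S^1$ nearest to $j$. Replace client $j$ by two clients:

- $j'$ has weight $c^1_j$, is located at $s(j)$, and has assignment $(1-\varepsilon)\mathbf e_{s(j)}+\varepsilon x^*_j$;
- $j''$ has weight $1-c^1_j$, is located at $j$, and has assignment $\varepsilon x_j^*$.

These assignments fit in the available mass. Define the coverage of $j$ as the weighted sum of the coverages of $j'$ and $j''$. It equals $(1-\varepsilon)c^1_j+\varepsilon c^*_j$, so by (7) all $r$ constraints hold.

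The large part of the assignment of $j'$ costs nothing. By the triangle inequality, the total weighted cost is at most $\varepsilon(L^1+6L)$.

Apply Lemma 3.1, preserving the usage and the total free mass. Let $S$ be the set of facilities in the resulting support, and let $X$ consist of those with no ordinary copy of value $1$. Then $S\setminus X$ satisfies the knapsack constraints, and $|X|\le N+4r+4$. The resulting coverage $c$ satisfies the coverage constraints. Moving each $j'$ back to $j$ gives
$$\sum_jc_j\,d(j,S)\le L^1+10\varepsilon(L^1+6L).$$
Replace $c$ by an optimal vertex of the LP that minimizes $\sum_jc_jd(j,S)$ over $[0,1]^C$ subject to the coverage constraints. It has at most $r$ fractional entries.

Finally, repeat the process of Section 4 until a run succeeds. By Lemmas 4.3, 4.6 and 5.1,
$$\mathbb E[L^1\mid\text{success}]\le\frac{(\beta+11\varepsilon)L}{1-2\varepsilon}.$$
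The expected cost is thus $(\beta+O(\varepsilon))L$. Rescaling $\varepsilon$ proves the theorem. ∎

## 6 Integral Solutions

We prove Theorem 1.3. For each guess below, we try all possibilities and keep the cheapest output with the required constraint guarantees. We rescale $\varepsilon$ at the end.

**(a)** Apply Theorem 1.2. Serve each fractionally served client fully, and open its nearest facility as an additional exempt facility. This adds at most $d(j,F)$ to the cost for each such client. If $C\subseteq F$, the added cost is zero, and this works for any $r$.

Otherwise, first guess the set $G$ of the $\lceil r/\varepsilon\rceil$ clients served by the optimum that have the largest $d(j,F)$. Add the coverage constraint $\sum_{j\in G}c_j\ge|G|$. Delete every other client with $d(j,F)>\min_{j'\in G}d(j',F)$. If the optimum serves fewer clients than this, guess all of them and delete the rest.

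The optimum remains feasible. At most $r+1$ clients are served fractionally, none of them is in $G$, and each has $d(j,F)\le\varepsilon\,\mathrm{OPT}/r$. They add at most $2\varepsilon\,\mathrm{OPT}$.

**(b)** Let $n_0$ bound the number of exempt facilities in (a). It depends only on $r$ and $\varepsilon$. Call a facility *heavy* if $w_i>\varepsilon W/n_0$ in some knapsack constraint.

The optimum opens at most $rn_0/\varepsilon$ heavy facilities. Guess them, subtract their weights from the budgets, and then set their weights to zero. Delete all other heavy facilities and apply (a). The exempt facilities add at most $\varepsilon W$ to each constraint.

**(c)** If $k\le rn_0/\varepsilon$, guess the optimal facilities, delete all others, and apply (a).

Otherwise apply (a) directly, obtaining at most $k+n_0$ facilities. Assign each served client to its nearest open facility. Give a facility a load equal to the sum, over the coverage constraints, of its fraction of the served weight. The loads sum to at most $r$.

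Close the lightest facilities until at most $k$ remain, and stop serving their clients. The total load removed is at most $rn_0/k\le\varepsilon$. ∎

## 7 Proof of the Comparison Inequality

We prove Lemma 2.1. Fix $\nu$, and put $u=1-\nu$. For fixed data, $\mathbb E_iZ_i$ is affine and nondecreasing in $m$. We will show that
$$\mathbb E_iZ_i\le0\ \text{ at }m=\nu+0.4u,\qquad\mathbb E_iZ_i\le1.92Pu^2\ \text{ at }m=1. \tag{8}$$
This suffices. For $m=\nu+au$ with $a\ge0.4$, interpolation gives the bound $3.2(a-0.4)Pu^2$, and $3.2(a-0.4)\le2a^2$.

### 7.1 Bounds for One Index

Assume $m\ge\nu$, and define
$$\lambda=1-P,\quad\chi=2Pm,\quad\theta=1/\bar\alpha,\quad\kappa=\frac{1-\sqrt\lambda}{1+\sqrt\lambda},\quad\zeta=\frac{\big((\sqrt{\alpha-1}-\sqrt\lambda)^+\big)^2}{P},$$
$$\eta=\chi-(2-\alpha)\theta,\qquad\gamma=\min\{1-\kappa-\chi,\ \lambda-\chi/2\}.$$
The properties of $A$ give $\chi\le\alpha-1\le m$. Also $\theta\ge1/2$ and $P/4\le\kappa\le0.35P$.

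For $q\in[0,1]$, let $\tilde q=\lambda q/(1-Pq)$. For $k\ge0$ and $w\in(0,1]$, AM–GM gives
$$(1-w)(k-\lambda/w)\le\big((\sqrt k-\sqrt\lambda)^+\big)^2. \tag{9}$$
Taking $w=1-Pq$ yields
$$q(\alpha-1)-\tilde q\le\zeta,\qquad q-\tilde q\le\kappa.$$

Fix an index $i$ and drop it from the notation. Write $x=D_t$ and $q=q_{ti}$, with expectations taken over $t$. The hypothesis gives $(1-q)R\le(1-\tilde q)(D+x)$.

Since $Z$ is affine in $s$, it suffices to consider $s\in\{0,1\}$. Put
$$\ell=(\alpha-1)D+\chi\le(\alpha-1)(D+1),\qquad\ell_1=\ell-Pm(D+1).$$
Because $\alpha-1\le m$, we have both $\ell_1\le\lambda\ell$ and $\ell_1\le\chi/2+\lambda(\alpha-1)D$.

**Claim 7.1.** If $D\ge\theta$, then $Z\le\zeta(D+1)+\mathbb E(\eta-x)^+$.

*Proof.* Let $Z'=(1-\rho)R+\rho\ell-D-1$. We have $Z\le Z'$ for $s=0$, and $Z\le\lambda Z'$ for $s=1$. Since $\ell-D\le\eta$, it suffices to show that
$$Z'\le\zeta(D+1)+\mathbb E(\ell-D-x)^+.$$

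If $R\le\ell$, then $Z'\le\ell-D-1\le0$.

If $\lambda R\ge\ell$, then $(1-q)R+q\ell\le(1-Pq)R\le D+x$ whenever $q<1$. Hence $Z'\le\mathbb E(\ell-D-x)^+$.

Otherwise $\lambda R<\ell<R$. For every $t$, the hypothesis gives
$$PRq\ge R-D-x-(\lambda R-D-x)^+.$$
Substitute its expectation into $Z'=R-D-1-\rho(R-\ell)$, and use $R-\ell<PR$. We obtain
$$Z'\le\frac{(R-D-1)(\ell-\lambda R)}{PR}+\mathbb E(\ell-D-x)^+ .$$
The first term is nonpositive if $R\le D+1$. Otherwise it is at most $\zeta(D+1)$, by (9) with $w=(D+1)/R$. ∎

**Claim 7.2.** If $D<\theta$, then $Z\le\zeta(D+1)-\gamma(1-D/\theta)+(-\gamma)^+D/\theta$.

*Proof.* Let $x'=\min\{x,D/\theta\}$. For $s=0$, use $\tilde q+1-q\ge1-\kappa$ and $\mathbb Ex=1$ to get
$$Z\le\mathbb E\big[q\ell-\tilde q(D+x')-(1-\kappa)(1-x')\big].$$
For fixed $q$, the bracket is affine in $(D,x')$. This point lies in the triangle with vertices $(0,0)$, $(\theta,0)$ and $(\theta,1)$, and has weight $1-D/\theta$ on the first vertex. At the three vertices, the bracket is at most
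$$-\gamma,\qquad-\gamma+\zeta\theta,\qquad\zeta(\theta+1),$$
respectively. The claim follows.

For $s=1$, use $\lambda\tilde q+1-q\ge\lambda$ to get
$$Z\le\mathbb E\big[q\ell_1-\lambda\tilde q(D+x')-\lambda(1-x')\big].$$
The two upper bounds on $\ell_1$ give the same three vertex bounds. ∎

Let $H=\mathbb E_i(1-D_i/\theta)^+$, so that $\Pr[D_i<\theta]\ge H$. Put $\eta_0=(\eta-\theta)^+$ and $\eta_1=\min\{\eta^+,\theta\}$. Then $\mathbb E(\eta-x)^+\le\eta_0+\eta_1H$. Provided that $(-\gamma)^+\le\eta_0$, the two claims give
$$\mathbb E_iZ_i\le2\zeta+(1-H)(\eta_0+\eta_1H)-\gamma H. \tag{10}$$

### 7.2 The Two Endpoints

First consider $m=1$, and regard all parameters as functions of $u$. Here
$$\eta=2P+1-2\theta>0,\qquad\gamma=1-\kappa-2P.$$
If $\gamma<0$, then $\chi>0.82$ and $\theta\le1/(1+\chi)<0.55$. In that case $\eta_0>\chi-0.65>-\gamma$. So (10) always applies.

Let $B(u)$ be the maximum of the right side of (10) over $H\in[0,1]$, and let $J(u)=\eta-\gamma$.

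Both functions are convex. With derivatives taken in $u$, we have $0<P'\le1/3$, $0<P''\le1/4$ and $\bar\alpha'=2uP'$. It follows that $P$, $\bar\alpha$, $-\theta$ and $\kappa$ are increasing and convex. Moreover,
$$\zeta=\max_{q\in[0,1]}\big(q(\bar\alpha-1)-\tilde q\big),\qquad\eta_0+\eta_1H=\max\{\eta H,\ \eta-\theta(1-H)\},$$
and these are maxima of convex functions of $u$.

Using $P=(1-(1+\nu)e^{-\nu})/\nu^2$, we obtain the following values, to four decimal places.

| $u$ | $0$ | $0.2$ | $0.4$ | $0.6$ | $0.8$ | $1$ |
|---|---|---|---|---|---|---|
| $P$ | 0.2642 | 0.2988 | 0.3386 | 0.3847 | 0.4381 | 0.5 |
| $\bar\alpha$ | 1.7358 | 1.7428 | 1.7669 | 1.8132 | 1.8882 | 2 |
| $\eta$ | 0.3762 | 0.4500 | 0.5453 | 0.6664 | 0.8170 | 1 |
| $J$ | −0.0187 | 0.1360 | 0.3255 | 0.5566 | 0.8362 | 1.1716 |
| $2.65Pu$ | 0 | 0.1583 | 0.3589 | 0.6117 | 0.9287 | 1.325 |
| $B$ | | | 0.0716 | 0.2350 | 0.4894 | 0.8579 |
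| $1.92Pu^2$ | | | 0.1040 | 0.2659 | 0.5383 | 0.96 |

The second derivatives of $2.65Pu$ and $1.92Pu^2$ are at most $2.5$ and $5$. On an interval of length $0.2$, these functions fall below their chords by at most $0.0125$ and $0.025$, respectively. The margins in the table are larger. By convexity,
$$J\le2.65Pu\ \text{ on }[0,1],\qquad B\le1.92Pu^2\ \text{ on }[0.4,1].$$

For $u\le0.4$ we have $\eta<\theta$. Writing $k=\bar\alpha-1-\lambda\ge0$, this gives
$$B\le\frac{k^2}{2\lambda P}+\frac{(J^+)^2}{4\eta}.$$
The functions $k$ and $J$ are convex and nonpositive at $0$, so $k/u$ and $J/u$ are nondecreasing. On $(0,0.2]$ we get
$$\frac B{u^2}\le\frac{0.208^2}{2(0.701)(0.264)}+\frac{0.68^2}{4(0.376)}<0.43<1.92P.$$
On $[0.2,0.4]$ we get
$$\frac B{u^2}\le\frac{0.264^2}{2(0.661)(0.298)}+\frac{0.814^2}{4(0.449)}<0.55<1.92P.$$
This proves the second part of (8).

Now lower $m$ from $1$ to $\nu+0.4u$. Both $\chi$ and $\alpha$ decrease by $1.2Pu$. So $\eta$ decreases by at least $1.8Pu$, and $\gamma$ increases by at least
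$$\min\{1.2Pu,\ 0.6Pu+\kappa\}\ge0.85Pu.$$
Since $J\le2.65Pu$, we now have $\eta\le\gamma$.

By convexity $P\le0.27+0.24u$, so $\chi=2P(1-0.6u)\le0.57$, and hence $\gamma\ge0$. From $\eta\le\chi$ and $\eta\le\gamma\le1-\chi$ we get $\eta\le1/2$, so $\eta_0=0$.

Finally, since $m\le(1+\nu)/2$,
$$\alpha-1-\lambda\le A(\nu)+(2-\nu)P(\nu)-2.$$
The right side vanishes at $\nu=0$ and $\nu=1$. Its second derivative is $\int_0^1s^3(2-\nu)e^{-\nu s}ds>0$, so it is nonpositive on $[0,1]$. Thus $\zeta=0$.

Inequality (10) now gives $\mathbb E_iZ_i\le(\eta^+-\gamma)H\le0$. This proves the first part of (8), and with it Lemma 2.1. ∎
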